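# Superrigidity of q-Gaussian factors in infinitely many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<|q|<1$ and let $H$ be an infinite-dimensional real Hilbert space. We determine all embeddings of the $q$-Gaussian factor $M_q(H)$ into amplifications $M_r(K)^t$. They exist only if $r=q$ and $t$ is an integer, and each is unitarily conjugate to a direct sum of second quantizations of isometries $H\to K$. In particular, $M_q(H)$ has trivial fundamental group, and its outer automorphism group is $O(H)$. We also show that no amplification of $M_q(H)$ is the von Neumann algebra of a discrete group.

## 1. Introduction

For $-1<q<1$ and a real Hilbert space $H$, let $M_q(H)$ be the von Neumann algebra generated by the $q$-Gaussian variables $s(h)$, $h\in H$, of Bożejko and Speicher [BS1, BKS]. A linear isometry $V:H\to K$ induces an embedding $\Gamma_q(V):M_q(H)\to M_q(K)$ with $s(h)\mapsto s(Vh)$.

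### Previous results

For finite-dimensional $H$ and small $|q|$, Guionnet and Shlyakhtenko [GS] proved that $M_q(H)\cong M_0(H)$. In infinite dimension the following is known.

* Caspers [Ca], building on [BCKW], proved that $M_q(\ell^2)\not\cong M_0(\ell^2)=L\mathbb F_\infty$ for $q\ne0$.
* Ding and Peterson [DP] observed that for $q\neq0$ the factor $M_q(\ell^2)$ is not biexact, and so does not embed in a free group factor.
* Ding and Yang [DY] proved that $M_q(H)\cong M_r(H)$ only if $q=r$. This is the strongest previous classification result.
* Isono [Is, Corollary G] proved, more generally for $q$-Araki–Woods factors, that $\Gamma_q(V)$ is outer for every orthogonal $V\ne1$.

### New results

All $*$-homomorphisms between von Neumann algebras are taken to be normal, but not necessarily unital.

**Theorem A.** *Let $0<|q|<1$ and $-1<r<1$. Let $H,K$ be real Hilbert spaces with $H$ infinite-dimensional, and let*
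$$\theta:M_q(H)\to \mathbb M_n(M_r(K))$$
*be a nonzero $*$-homomorphism. Then $r=q$. Moreover, there are an integer $1\le t\le n$, linear isometries $V_1,\dots,V_t:H\to K$, and a matrix $v\in\mathbb M_{n,t}(M_q(K))$ with $v^*v=1$ and $vv^*=\theta(1)$, such that*
$$\theta(a)=v\,\operatorname{diag}\big(\Gamma_q(V_1)(a),\dots,\Gamma_q(V_t)(a)\big)\,v^*\qquad(a\in M_q(H)).$$
*The list $V_1,\dots,V_t$ is unique up to order.*

**Corollary B.** *Let $q,r,H,K$ be as above, with $\dim K\ge2$, and let $t,t'>0$.*

1. *$M_q(H)^t$ embeds unitally in $M_r(K)^{t'}$ if and only if $q=r$, $t'/t\in\mathbb N$ and $\dim H\le\dim K$.*
2. *$M_q(H)^t\cong M_r(K)^{t'}$ if and only if $q=r$, $t=t'$ and $\dim H=\dim K$. In particular, $M_q(H)$ has trivial fundamental group.*
3. *Every unital endomorphism of $M_q(H)$ has the form $\operatorname{Ad}u\circ\Gamma_q(V)$, with $u$ unitary and $V$ a uniquely determined isometry of $H$. The map $O(H)\to\operatorname{Out}(M_q(H))$ is a group isomorphism.*
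4. *Every finite-index subfactor of $M_q(H)$ has integer index.*

The theorem of Ding and Yang is the case $t=t'=1$, $H=K$ of part 2. Our second theorem replaces $\mathbb F_\infty$ in Caspers's theorem by an arbitrary group.

**Theorem C.** *Let $0<|q|<1$ and let $H$ be infinite-dimensional. There is no discrete group $G$ admitting injective $*$-homomorphisms $M_q(H)\to\mathbb M_m(LG)$ and $LG\to\mathbb M_n(M_q(H))$ for some $m,n$. In particular, $M_q(H)^t\not\cong LG$ for every $t>0$ and every $G$.*

Both hypotheses on the source algebra are needed. For $q=0$, the factor $L\mathbb F_\infty$ has fundamental group $\mathbb R_{>0}$ [Ra]. For finite-dimensional $H$, the statements fail by [GS]. For descriptions of all embeddings within other families of II₁ factors, see [PV].

### Method

Take an orthonormal sequence $(e_j)$ in $H$ and consider $x=(\theta(s(e_j)))_j$ in an ultrapower of the target. We first show that $x$ has no component of infinite degree (Section 4). This step adapts known arguments.

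The main new step is an exact commutation relation between operators built from $x$ and the lowest-weight vectors of the ultrapower (Section 5). It produces commuting self-adjoint operators, and suitable joint eigenvectors of these operators are the columns of $v$. After conjugation by $v$, the map $\theta$ respects the Fock grading, and low-order moments determine it.

## 2. Preliminaries

Inner products are linear in the first variable, and $0^0=1$. Fix $r\in(-1,1)$ and a real Hilbert space $K$, and put $M=M_r(K)$.

The Fock space $\bigoplus_{d\ge0}K_{\mathbb C}^{\otimes d}$ has vacuum $\Omega$ and inner product
$$\langle f_1\otimes\dots\otimes f_d,\ g_1\otimes\dots\otimes g_d\rangle=\sum_{\pi\in S_d}r^{\operatorname{inv}(\pi)}\prod_i\langle f_i,g_{\pi(i)}\rangle .$$
A *word* is an elementary tensor of vectors from $K$. Let $P_d$ be the projection onto degree $d$, and put $Q=\sum_d r^dP_d$. The zero vector counts as homogeneous of every degree. Let $\ell(f)$ and $\rho(f)$ be the left and right creation operators, so that $s(f)=\ell(f)+\ell(f)^*$.

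We use the following standard facts [BS1, BS2, BKS].

**(F1)** The vacuum state $\tau$ is a faithful normal trace on $M$, and $a\mapsto a\Omega$ identifies $L^2(M)$ with the Fock space. The involution reverses words. Right multiplication by $s(f)$ is $\rho(f)+\rho(f)^*$. If $\dim K\ge2$, then $M$ is a II₁ factor [Ri].

**(F2)** For $f,g\in K$,
$$\begin{aligned}
\ell(f)^*\ell(g)&=\langle f,g\rangle+r\,\ell(g)\ell(f)^*, &\qquad [\ell(f),\rho(g)]&=0,\\
\rho(f)^*\rho(g)&=\langle f,g\rangle+r\,\rho(g)\rho(f)^*, & [\ell(f)^*,\rho(g)]&=\langle f,g\rangle Q .
\end{aligned}$$

**(F3)** For orthonormal $(f_i)$ we have $\|\sum_i\ell(f_i)\ell(f_i)^*\|\le(1-|r|)^{-1}$. In each fixed degree, the Fock norm is equivalent to the usual tensor norm.

**(F4)** A contraction $V:K\to K'$ induces a normal, trace-preserving, unital completely positive map $\Gamma_r(V)$, which acts on $L^2$ as $\bigoplus_d V^{\otimes d}$. It is a $*$-homomorphism if $V$ is an isometry. For $u\in[-1,1]$ we write $T_u=\Gamma_r(u\cdot1)$. This map multiplies degree $d$ by $u^d$.

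**(F5)** The element of $M$ corresponding to a word is given by the Wick formula
$$W(f_1\otimes\dots\otimes f_d)=\sum_{I\subset\{1,\dots,d\}}r^{\#\{(i,i')\,:\,i\in I,\ i'\notin I,\ i>i'\}}\prod_{i\in I}\ell(f_i)\prod_{i\notin I}\ell(f_i)^*,$$
with both products in increasing order.

Let $\mathcal P(K)$ be the unital $*$-algebra generated by the $s(f)$. Its elements are called polynomials. The vector $s(f_1)\cdots s(f_d)\Omega$ equals $f_1\otimes\dots\otimes f_d$ plus shorter words. Hence $\mathcal P(K)$ is the tensor algebra of $K_{\mathbb C}$, and $\mathcal P(K)\Omega$ is the span of the words.

We need a crude form of the inequalities of Bożejko [Bo] and Nou [No].

**Lemma 2.1.** *Vectors of a fixed degree in $L^2(M)$ belong to $M$, and on them the operator norm is equivalent to $\|\cdot\|_2$. The same holds for vectors of a fixed bidegree in $L^2(M\bar\otimes M)$.*

*Proof.* Let $w$ run through the words of length $d$ in an orthonormal basis, and let $(b_w)$ be a finitely supported family of operators. By (F5), $\sum_wW(w)\otimes b_w$ is a combination, with coefficients of modulus at most 1, of $2^d$ expressions
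$$\sum_w\ell(w')\ell(w'')^*\otimes b_w .$$
Here $\ell(w')$ and $\ell(w'')$ are products of creation operators, and $w\mapsto(w',w'')$ is injective. Each expression factors as a row, times the matrix with entries $b_w$, times a column. By (F3),
$$\Big\|\sum_wW(w)\otimes b_w\Big\|\le2^d(1-|r|)^{-d/2}\Big(\sum_w\|b_w\|^2\Big)^{1/2}.$$
Apply this once for $M$ and twice for $M\bar\otimes M$, and use the norm equivalence in (F3). ∎

Fix a free ultrafilter $\omega$ on $\mathbb N$. For a tracial von Neumann algebra $A$, let $A^\omega$ be its tracial ultrapower. We regard $L^2(A^\omega)$ as a closed subspace of the Hilbert space ultrapower $L^2(A)^\omega$.

Bounded operators on $L^2(A)$ act coordinatewise on $L^2(A)^\omega$, and we keep the same symbols for them. The left and right actions of $A$ on $L^2(A^\omega)$ are normal. The conditional expectation $E_A:A^\omega\to A$ is the weak limit along $\omega$.

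## 3. Lowest-weight vectors

A *graded module* over $K$ is a Hilbert space $\mathcal G=\bigoplus_{d\ge0}\mathcal G_d$ with bounded operators $\ell(f),\rho(f)$ that depend linearly on $f\in K$, raise degree by one, and satisfy (F2), where $Q=r^d$ on $\mathcal G_d$. The operators $\ell(f)+\ell(f)^*$ and $\rho(f)+\rho(f)^*$ then define commuting left and right actions of $\mathcal P(K)$. Put
$$\begin{aligned}
\mathcal L_m(\mathcal G)&=\{\lambda\in\mathcal G_m:\ell(f)^*\lambda=0\text{ for all }f\in K\},\\
\mathcal Z_k(\mathcal G)&=\{\zeta\in\mathcal L_k(\mathcal G):\rho(f)^*\zeta=0\text{ for all }f\in K\}.
\end{aligned}$$
The next lemma is a Wold decomposition. Part (b) is related to the ideal filtration in [DY, Section 4].

**Lemma 3.1.** *Let $\mathcal G$ be a graded module and let $a,b\in\mathcal P(K)$.*

*(a) For $\lambda\in\mathcal L_m(\mathcal G)$ and $\lambda'\in\mathcal L_{m'}(\mathcal G)$,*
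$$\langle a\lambda,b\lambda'\rangle=\tau(b^*a)\langle\lambda,\lambda'\rangle.$$
*If $a$ has degree $d$, then $a\lambda$ has degree $d+m$. The vectors $a\lambda$, as $a$, $m$ and $\lambda$ vary, span a dense subspace of $\mathcal G$.*

*(b) For $\zeta\in\mathcal Z_k(\mathcal G)$ and $\zeta'\in\mathcal Z_{k'}(\mathcal G)$,*
$$\langle a\zeta b,\zeta'\rangle=\tau\big(T_{r^k}(a)\,b\big)\langle\zeta,\zeta'\rangle. \tag{3.1}$$
*Let $\mathcal G^{(k)}$ be the closed span of $\mathcal P(K)\mathcal Z_k(\mathcal G)\mathcal P(K)$. Then $\mathcal G=\bigoplus_k\mathcal G^{(k)}$. Each $\mathcal G^{(k)}$ is a graded submodule, it vanishes in degrees below $k$, and its degree $k$ part is $\mathcal Z_k(\mathcal G)$.*

*Proof.* For a word $\xi=f_1\otimes\dots\otimes f_d$ put $\ell(\xi)=\ell(f_1)\cdots\ell(f_d)$ and $\rho(\xi)=\rho(f_d)\cdots\rho(f_1)$, and extend linearly.

(a) By (F2), $\ell(f)^*\ell(\xi)\lambda=\ell(\ell(f)^*\xi)\lambda$. Thus $\xi\mapsto\ell(\xi)\lambda$ intertwines the left creation and annihilation operators, and so $a\lambda=\ell(a\Omega)\lambda$. This gives the statement on degrees.

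Since $\lambda'$ is orthogonal to the ranges of the $\ell(f)$, we also get $\langle a\lambda,\lambda'\rangle=\tau(a)\langle\lambda,\lambda'\rangle$. Apply this to $b^*a$. Density follows by induction on $d$, because $\mathcal G_d\ominus\mathcal L_d(\mathcal G)$ is the closed span of the spaces $\ell(f)\mathcal G_{d-1}$.

(b) Symmetrically, $\zeta b=\rho(b\Omega)\zeta$. The last relation in (F2) gives
$$\ell(f)^*\rho(\eta)\zeta=r^k\rho(\ell(f)^*\eta)\zeta .$$
Hence, for $a$ of degree $d$,
$$\langle\zeta b,a\zeta'\rangle=r^{kd}\big\langle\rho\big(\ell(a\Omega)^*b\Omega\big)\zeta,\zeta'\big\rangle=r^{kd}\,\tau(a^*b)\langle\zeta,\zeta'\rangle .$$
The last equality holds because $\zeta'$ is orthogonal to the ranges of the $\rho(f)$. This proves (3.1), and with it the orthogonality of the $\mathcal G^{(k)}$.

By (F2), a left or right annihilation operator maps $\ell(\xi)\rho(\eta)\zeta$ to a combination of vectors of the same form with smaller total word length. Induction on this length shows that the vectors $\ell(\xi)\rho(\eta)\zeta$ span the same space as $\mathcal P(K)\zeta\mathcal P(K)$. So $\mathcal G^{(k)}$ is graded, is invariant under all creation and annihilation operators, and has the stated lowest degree part.

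Finally, $\mathcal G_d\ominus\mathcal Z_d(\mathcal G)$ is the closed span of the spaces $\ell(f)\mathcal G_{d-1}$ and $\rho(f)\mathcal G_{d-1}$. By induction on $d$, the $\mathcal G^{(k)}$ span $\mathcal G$. ∎

Our main example is the finite-degree part of the ultrapower,
$$\mathcal E=\bigoplus_{d\ge0}P_d\big(L^2(M)^\omega\big).$$
Write $\mathcal L_m=\mathcal L_m(\mathcal E)$ and $\mathcal Z_k=\mathcal Z_k(\mathcal E)$.

By Lemma 2.1, homogeneous vectors of $\mathcal E$ belong to $M^\omega$. Thus $\mathcal E\subset L^2(M^\omega)$, and by normality each $\mathcal E^{(k)}$ is an $M$-subbimodule. Each $\mathcal Z_k$ is closed under adjoints, so it has an orthonormal basis of self-adjoint elements.

By Lemma 3.1 and $L^2$-continuity, the following hold for all $a\in M$:
$$T_u(a\lambda)=u^m\,T_u(a)\lambda\qquad(\lambda\in\mathcal L_m), \tag{3.2}$$
$$E_M(\zeta'^*a\zeta)=\langle\zeta,\zeta'\rangle\,T_{r^k}(a)\qquad(\zeta,\zeta'\in\mathcal Z_k). \tag{3.3}$$

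**Standing notation.** From now on $N=M_q(H)$, where $0<|q|<1$ and $H$ is infinite-dimensional. Fix an orthonormal sequence $(e_j)$ in $H$ and put $s_j=s(e_j)$.

The element $(s_j)_\omega$ is a self-adjoint unit vector in the space $\mathcal Z_1$ associated with $N$. Applying (3.3) and the adjoint of (3.2) to $N$, we get for $a\in N$
$$\lim_{j\to\omega}s_jas_j=T_q(a)\ \text{ weakly},\qquad\lim_{j\to\omega}\|T_q(s_ja)-q\,s_jT_q(a)\|_2=0. \tag{3.4}$$

Whenever $\theta$ is a $*$-homomorphism from $N$ to a tracial von Neumann algebra $A$, we write
$$x_j=\theta(s_j)\in A,\qquad x=(x_j)_\omega\in A^\omega .$$
Since $N$ is a factor, $\|\theta(a)\|_2=\tau(\theta(1))^{1/2}\|a\|_2$. In particular, $x\neq0$ if $\theta\ne0$. By (3.4),
$$E_A(x\,\theta(a)\,x)=\theta(T_q(a))\qquad(a\in N). \tag{3.5}$$

## 4. There is no component of infinite degree

Let $D$ be a tracial von Neumann algebra and put $A=M\bar\otimes D$. On $L^2(A)^\omega$, let $\Pi$ be the sum of the mutually orthogonal projections $P_d\otimes1$.

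The projection $\Pi$ is the strong limit of $T_u\otimes1$ as $u\uparrow1$, so it preserves $L^2(A^\omega)$. It commutes with left and right multiplication by $s(f)\otimes1$ and by $1\otimes D$. By normality, it is an $A$-bimodule map on $L^2(A^\omega)$.

Consider the $A$-bimodule
$$\mathcal C=L^2(M)\otimes L^2(M)\otimes L^2(D),$$
where $A$ acts from the left on legs 1 and 3, and from the right on legs 2 and 3. Let $\sigma(a,b)\in M\bar\otimes M^{\rm op}\bar\otimes B(L^2(D))$ be the operator $\xi\mapsto a\xi b$ on $\mathcal C$.

The next lemma is a variant of [DY, Section 3] and [Is, Theorem A]. Its proof follows the deformation argument of [Av, DP, DY].

**Lemma 4.1.** *If $\xi\in L^2(A^\omega)$ and $\Pi\xi=0$, then for all finite families $a_i,b_i\in A$,*
$$\Big\|\sum_ia_i\xi b_i\Big\|\le\Big\|\sum_i\sigma(a_i,b_i)\Big\|\,\|\xi\|. \tag{4.1}$$

*Proof.* For a finite-dimensional subspace $K_0\subset K$, let $E_0$ be the conditional expectation of $M$ onto $M_0=M_r(K_0)$. Applying $E_0\otimes\mathrm{id}$ to all $a_i,b_i$ does not increase the right side of (4.1), since $E_0\otimes E_0^{\rm op}\otimes\mathrm{id}$ is contractive. As $K_0$ increases, the resulting left sides converge to the original one. So we may assume $a_i,b_i\in M_0\bar\otimes D$.

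Identify $K$ with $K\oplus0\subset K\oplus K$. In $L^2(M_r(K\oplus K))$ consider words whose letters each lie in one of the two summands. Let $R_\nu$ be the projection onto the closed span of those with exactly $\nu$ letters in the second summand. These projections are mutually orthogonal, with sum 1.

Choose $m\geq 1$ with $r^{2m}\dim K_0<1$, and let $\mathcal G$ be the range of $\sum_{\nu\ge m}R_\nu$. It is a graded module over $K_0$ that vanishes in degrees below $m$. By Lemma 3.1(b), it is a direct sum of cyclic $M_0$-bimodules with coefficients
$$a\otimes b^{\rm op}\mapsto\tau(T_{r^k}(a)b),\qquad k\ge m.$$
For these $k$, the operator $T_{r^k}$ is Hilbert–Schmidt on $L^2(M_0)$, because $\sum_d r^{2kd}(\dim K_0)^d<\infty$. So each coefficient is bounded for the $L^2$-norm of $M_0\bar\otimes M_0^{\rm op}$, and it extends to a normal state on that algebra.

Thus $\mathcal G$ is a normal representation of $M_0\bar\otimes M_0^{\rm op}$. Tensoring with $B(L^2(D))$ shows that (4.1) holds for all vectors of $\mathcal G\otimes L^2(D)$, and hence for all vectors of its ultrapower.

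For $0<\varepsilon<\pi/2$ define the isometry $U f=(\cos\varepsilon\, f,\sin\varepsilon\, f)$, and put $\alpha_\varepsilon=\Gamma_r(U)\otimes\mathrm{id}_D$. On $L^2$-spaces we have
$$\Gamma_r(1\oplus u)=\sum_\nu u^\nu R_\nu,\qquad \Gamma_r(U)^*\Gamma_r(1\oplus u)\Gamma_r(U)=T_{\cos^2\varepsilon+u\sin^2\varepsilon}.$$
Comparing coefficients of $u^\nu$ gives
$$\Gamma_r(U)^*R_\nu\Gamma_r(U)=\sum_{d\ge\nu}\binom d\nu(\sin\varepsilon)^{2\nu}(\cos\varepsilon)^{2(d-\nu)}P_d .$$
The coefficients tend to 0 as $d\to\infty$, so this series converges in norm. Since $\Pi\xi=0$, it follows that $(R_\nu\otimes1)\alpha_\varepsilon(\xi)=0$ for each $\nu$. Hence $\alpha_\varepsilon(\xi)\in(\mathcal G\otimes L^2(D))^\omega$, and (4.1) holds for $\alpha_\varepsilon(\xi)$.

As $\alpha_\varepsilon$ is isometric, it remains to show that, for $a,b\in A$ and $\eta\in L^2(A^\omega)$,
$$\|a\,\alpha_\varepsilon(\eta)\,b-\alpha_\varepsilon(a\eta b)\|\to0\qquad(\varepsilon\to0).$$
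For $\eta\in A^\omega$, this norm is at most
$$\|\eta\|_\infty\big(\|a-\alpha_\varepsilon(a)\|_2\|b\|+\|a\|\,\|b-\alpha_\varepsilon(b)\|_2\big),$$
which tends to 0. The general case follows by density and uniform boundedness. ∎

The averaging in the next proof goes back to [BKS]. The comparison with the minimal tensor norm is as in [No, BCKW, Ca].

**Proposition 4.2.** *Let $\theta:N\to M\bar\otimes D$ be a $*$-homomorphism such that $a\otimes b^{\rm op}\mapsto\sigma(\theta(a),\theta(b))$ is contractive on $N\otimes_{\min}N^{\rm op}$. Then $\Pi x=x$. The hypothesis always holds if $D=\mathbb M_n(\mathbb C)$.*

*Proof.* Put $S_\nu(\xi)=\frac1\nu\sum_{i\le\nu}x_i\xi x_i$. For $i\ne j$,
$$s_is_js_i-qs_j=W(e_i\otimes e_j\otimes e_i).$$
For fixed $j$ these vectors are mutually orthogonal, with squared norm $1+q^3$. Hence $\|S_\nu(x)-qx\|_2\le(2/\nu)^{1/2}$. Since $\Pi$ is a bimodule map, the vector $x'=(1-\Pi)x$ satisfies $S_\nu(x')\to qx'$.

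On the other hand, (F3) gives
$$\Big\|\sum_{i\le\nu}s_i\otimes s_i^{\rm op}\Big\|_{\min}\le2\Big\|\sum_{i\le\nu}\ell(e_i)\otimes s_i^{\rm op}\Big\|\le2(1-|q|)^{-1/2}\|s_1\|\sqrt\nu .$$
By Lemma 4.1, $S_\nu(x')\to0$. As $q\ne0$, we conclude that $x'=0$.

If $D=\mathbb M_n(\mathbb C)$, then $\mathcal C$ is the tensor product of the left $A$-module of columns over $L^2(M)$ with the right $A$-module of rows. So it is a representation of $A\otimes_{\min}A^{\rm op}$. ∎

## 5. An exact commutation relation

Let $A$ be any tracial von Neumann algebra and let $\theta:N\to\mathbb M_n(A)$ be a $*$-homomorphism. Let $\mathcal H=L^2(A)^n$ be the space of columns. For $\lambda=(\lambda_j)_\omega\in A^\omega$, define $B_\lambda\in B(\mathcal H)$ by
$$\langle B_\lambda\eta,\eta'\rangle=\langle x\eta,\eta'\lambda\rangle=\lim_{j\to\omega}\langle x_j\eta,\eta'\lambda_j\rangle .$$
Testing on columns with a single nonzero entry shows that
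$$B_\lambda=0\iff\text{all entries of $x$ are orthogonal to }A\lambda A. \tag{5.1}$$

**Proposition 5.1.** *Let $\zeta\in A^\omega$ be self-adjoint, and put $\Phi(a)=E_A(\zeta a\zeta)$ for $a\in A$. Suppose that $\lambda=(\lambda_j)_\omega\in A^\omega$ and $\gamma\in\mathbb R$ satisfy*
$$\lim_{j\to\omega}\|\Phi(a\lambda_j)-\gamma\,\Phi(a)\lambda_j\|_2=0\qquad(a\in A). \tag{5.2}$$
*Then $B_\zeta$ is self-adjoint, and*
$$\gamma\,B_\zeta B_\lambda=q\,B_\lambda B_\zeta .$$
*In particular, if $\lambda=\zeta$ and $B_\zeta\ne0$, then $\gamma=q$.*

*Proof.* Let $E:L^2(A^\omega)^n\to\mathcal H$ be the orthogonal projection. Then $B_\zeta\eta=E(x\eta\zeta)$. This is the compression of a product of two commuting self-adjoint operators, so it is self-adjoint.

In what follows, $x_j$ and $\lambda_j$ are regarded as constant elements of the ultrapower. We claim that for every $\xi\in L^2(A^\omega)^n$,
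$$\lim_{j\to\omega}\|E(x\,x_j\,\xi)-q\,x_jE(x\xi)\|=0, \tag{5.3}$$
$$\lim_{j\to\omega}\|E(\xi\,\lambda_j\,\zeta)-\gamma\,E(\xi\zeta)\lambda_j\|=0. \tag{5.4}$$
The operators involved are uniformly bounded in $j$. So it suffices to check each statement on some set of vectors and on the orthogonal complement of that set.

For (5.3), take $\xi=\theta(a)x\eta$ with $a\in N$ and $\eta\in A^n$. By (3.5) the difference is
$$\theta\big(T_q(s_ja)-qs_jT_q(a)\big)\eta,$$
which tends to 0 by (3.4). If $\xi$ is orthogonal to all such vectors, then it is orthogonal to $x_jx\mathcal H$ and to $x\mathcal H$, so both terms vanish.

For (5.4), take $\xi=\eta\zeta a$ with $\eta\in A^n$ and $a\in A$. The difference is
$$\eta\big(\Phi(a\lambda_j)-\gamma\Phi(a)\lambda_j\big),$$
which tends to 0 by (5.2). If $\xi$ is orthogonal to all such vectors, then it is orthogonal to $\mathcal H\zeta\lambda_j^*$ and to $\mathcal H\zeta$, so both terms vanish. This proves the claim.

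Now let $\eta,\eta'\in\mathcal H$. Taking $\xi=\eta\zeta$ in (5.3) and $\xi=x\eta'$ in (5.4) gives, along $\omega$,
$$\|B_\zeta(x_j\eta)-q\,x_jB_\zeta\eta\|\to0,\qquad\|B_\zeta(\eta'\lambda_j)-\gamma\,(B_\zeta\eta')\lambda_j\|\to0 .$$
Therefore
$$q\langle B_\lambda B_\zeta\eta,\eta'\rangle=\lim_{j\to\omega}\langle B_\zeta(x_j\eta),\eta'\lambda_j\rangle=\lim_{j\to\omega}\langle x_j\eta,B_\zeta(\eta'\lambda_j)\rangle=\gamma\langle B_\lambda\eta,B_\zeta\eta'\rangle .$$
This is the asserted relation. The last statement follows because a nonzero self-adjoint operator has nonzero square. ∎

## 6. Proof of Theorem A

Let $\theta:N\to\mathbb M_n(M)$ be nonzero, where $M=M_r(K)$. Put $p=\theta(1)$, and use the notation of Section 5 with $A=M$. By (3.5),
$$\langle x\eta,x\eta'\rangle=\langle p\eta,\eta'\rangle\qquad(\eta,\eta'\in\mathcal H). \tag{6.1}$$
By Proposition 4.2, the entries of $x$ lie in $\mathcal E=\bigoplus_k\mathcal E^{(k)}$.

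### Step 1. We have $q=r^{k^2}$ for some $k\ge1$

Let $\zeta\in\mathcal Z_k$ be a self-adjoint unit vector and let $\lambda\in\mathcal L_m$. By (3.3) and (3.2), Proposition 5.1 applies with $\Phi=T_{r^k}$ and $\gamma=r^{km}$. Thus
$$r^{km}B_\zeta B_\lambda=q\,B_\lambda B_\zeta, \tag{6.2}$$
and $B_\zeta=0$ unless $q=r^{k^2}$.

Since $x\ne0$, (5.1) shows that $q=r^{k^2}$ for some $k$. Since $0<|q|<1$, this $k$ is unique, $k\ge1$, and $r\ne0$. Fix this $k$. By (5.1) again, all entries of $x$ lie in $\mathcal E^{(k)}$.

Choose an orthonormal basis $(\zeta_\mu)$ of $\mathcal Z_k$ consisting of self-adjoint elements, and write $B_\mu=B_{\zeta_\mu}$. By (6.2), the self-adjoint operators $B_\mu$ commute with each other.

Let $\Lambda$ be the union of orthonormal bases of the spaces $\mathcal L_m(\mathcal E^{(k)})\subset\mathcal L_m$, for $m>k$. Apply Lemma 3.1(a) to $\mathcal E^{(k)}$. It shows that the maps $\eta\mapsto\eta\zeta_\mu$ and $\eta\mapsto\eta\lambda$, for $\lambda\in\Lambda$, are isometries on $\mathcal H$ whose ranges are mutually orthogonal and span $(\mathcal E^{(k)})^n$. Hence
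$$x\eta=\sum_\mu(B_\mu\eta)\zeta_\mu+\sum_{\lambda\in\Lambda}(B_\lambda\eta)\lambda,\qquad
\|p\eta\|^2=\sum_\mu\|B_\mu\eta\|^2+\sum_{\lambda\in\Lambda}\|B_\lambda\eta\|^2. \tag{6.3}$$
In particular, $C=\sum_\mu B_\mu^2$ converges strongly and $0\le C\le p$. By (6.2),
$$B_\lambda C=r^{2k(m-k)}\,CB_\lambda\qquad(\lambda\in\Lambda\text{ of degree }m). \tag{6.4}$$

### Step 2. The element $x$ can be diagonalized over $M$

Put $\mathcal V=\ker(1-C)\subset p\mathcal H$.

**Claim.** *If $p'\le p$ is a nonzero projection of $\mathbb M_n(M)$ that commutes with $x$, then $p'\mathcal H\cap\mathcal V\ne0$.*

The projection $p'$ commutes with all $B_\mu$ and $B_\lambda$, directly from their definition. The matrix $xp'$ is nonzero by (6.1), and its entries lie in $\mathcal E^{(k)}$. As in (5.1), it follows that $B_\mu p'\ne0$ for some $\mu$. Thus $c=\|Cp'\|>0$.

Let $g(u)=\max(u-r^{2k}c,0)$. Then $g(Cp')\ne0$. For $\lambda\in\Lambda$ of degree $m>k$, (6.4) gives
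$$B_\lambda\,g(Cp')=g\big(r^{2k(m-k)}Cp'\big)B_\lambda=0.$$
Any vector $\eta$ in the range of $g(Cp')$ lies in $p'\mathcal H$, and by (6.3) it satisfies $\langle C\eta,\eta\rangle=\|\eta\|^2$. So $\eta\in\mathcal V$, which proves the claim.

The space $\mathcal V$ is invariant under the $B_\mu$, since they commute with $C$. By (6.3),
$$x\eta=\sum_\mu(B_\mu\eta)\zeta_\mu\qquad(\eta\in\mathcal V). \tag{6.5}$$
Let $b\in\mathcal P(K)$ be homogeneous of degree $d\ge1$. For $\eta,\eta'\in\mathcal V$, equations (6.1), (6.5) and (3.3) give
$$\langle\eta b,\eta'\rangle=\langle x\eta b,x\eta'\rangle=r^{kd}\sum_\mu\langle(B_\mu\eta)b,B_\mu\eta'\rangle .$$
So the compression $S$ to $\mathcal V$ of right multiplication by $b$ satisfies $S=r^{kd}\sum_\mu B_\mu SB_\mu$. Since $\sum_\mu B_\mu^2=1$ on $\mathcal V$, we get $\|S\|\le|r|^{kd}\|S\|$, and so $S=0$. It follows that
$$\langle\eta b,\eta'\rangle=\tau(b)\langle\eta,\eta'\rangle\qquad(b\in M,\ \eta,\eta'\in\mathcal V).$$
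In particular $\|\eta b\|=\|\eta\|\,\|b\|_2$. Hence the entries of every $\eta\in\mathcal V$ belong to $M$, and
$$\eta'^*\eta=\langle\eta,\eta'\rangle1\qquad(\eta,\eta'\in\mathcal V).$$

An orthonormal family in $\mathcal V$ therefore gives mutually orthogonal projections $\eta\eta^*\le p$, each with $(\operatorname{Tr}\otimes\tau)(\eta\eta^*)=1$. Hence $t=\dim\mathcal V$ is at most $n$. By the claim, $t\ge1$.

Choose an orthonormal basis $\eta_1,\dots,\eta_t$ of $\mathcal V$ consisting of joint eigenvectors of the $B_\mu$. The eigenvalues are real, so (6.5) gives $x\eta_i=\eta_iz_i$ for self-adjoint unit vectors $z_i\in\mathcal Z_k$.

Let $v\in\mathbb M_{n,t}(M)$ have columns $\eta_1,\dots,\eta_t$. Then $v^*v=1$ and $vv^*\le p$. The element $xvv^*=v\operatorname{diag}(z_i)v^*$ is self-adjoint, so $vv^*$ commutes with $x$. Thus the projection $p-vv^*$ commutes with $x$ and annihilates $\mathcal V$. By the claim, it is zero.

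Replace $\theta$ by $v^*\theta(\cdot)v$. From now on,
$$\theta:N\to\mathbb M_t(M)\ \text{ is unital},\qquad x=\operatorname{diag}(z_1,\dots,z_t).$$

### Step 3. We have $k=1$, and so $r=q$

Taking entries in (3.5) and using (3.3), we get
$$\langle z_i,z_{i'}\rangle\,T_{r^k}\big(\theta(a)_{ii'}\big)=\theta(T_q(a))_{ii'} .$$
If $a\in N$ has degree $m$ and $P_d(\theta(a)_{ii'})\ne0$, it follows that
$$\langle z_i,z_{i'}\rangle\,r^{kd}=r^{k^2m}. \tag{6.6}$$
At most one $d$ satisfies this equation. So every entry of $\theta(a)$ is homogeneous, and the entry $\theta(a)_{ii'}$ has degree $km$ whenever $z_i=z_{i'}$.

Suppose that $k\ge2$. Let $h\in H$ and $f\in K$ be unit vectors, and put $y=\theta(s(h))$. The element $(y^2)_{ii}-1$ has degree $2k\neq2$, while $s(f)^2-1$ has degree 2. Therefore
$$0=\tau\big((s(f)^2-1)(y^2)_{ii}\big)=\sum_{i'}\big(\|s(f)y_{ii'}\|_2^2-\|y_{ii'}\|_2^2\big)=(1+r)\sum_{i'}\|\ell(f)^*y_{ii'}\Omega\|^2 .$$
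The last equality uses (F2) and the homogeneity of $y_{ii'}$.

So every $y_{ii'}\Omega$ is killed by all left annihilation operators, and $y_{ii'}$ is a scalar. Then $\theta$ embeds the II₁ factor $N$ in $\mathbb M_t(\mathbb C)$, which is impossible. Hence $k=1$ and $r=q$.

### Step 4. The entries of $\theta(s(h))$ have degree one

A self-adjoint unit vector $z\in\mathcal Z_1$ has the form $(s(f_j))_\omega$, with unit vectors $f_j\in K$ tending weakly to 0 along $\omega$. So $z^2-1=(f_j\otimes f_j)_\omega$ lies in $\mathcal Z_2$. For two such vectors $z,z'$ we have
$$\langle z^2-1,z'^2-1\rangle=(1+q)\langle z,z'\rangle^2 .$$

Extend $(e_j)$ to an orthonormal basis of $H$. Let $h$ be a vector of this basis, and put $y=\theta(s(h))$. Whenever $e_j\ne h$,
$$s(h)(s_j^2-1)s(h)-q^2(s_j^2-1)=W(h\otimes e_j\otimes e_j\otimes h).$$
By Step 3, the diagonal entries of the image of this element have degree 4. Passing to the ultrapower, we find that
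$$\sum_{i'}y_{ii'}(z_{i'}^2-1)y_{ii'}^*-q^2(z_i^2-1)$$
has degree 4.

Take its inner product with $z^2-1$, where $z\in\mathcal Z_1$ is any self-adjoint unit vector orthogonal to $z_i$. By (3.3) for $\mathcal Z_2$,
$$\sum_{i'}\|T_q(y_{ii'})\|_2^2\,\langle z_{i'},z\rangle^2=0 .$$
All terms are nonnegative, and $T_q$ is injective. So $y_{ii'}\ne0$ implies $z_{i'}=\pm z_i$. Equation (6.6) then reads $\pm q^d=q$, which forces $d=1$ and $z_{i'}=z_i$.

By linearity and continuity, the following holds for every $h\in H$: all entries $\theta(s(h))_{ii'}$ have degree one, and they vanish unless $z_i=z_{i'}$.

### Step 5. The matrix coefficients commute

Let $h,h'\in H$ be unit vectors. By Step 4, there are a finite orthonormal family $(f_\beta)$ in $K$ and self-adjoint matrices $c_\beta,c'_\beta\in\mathbb M_t(\mathbb C)$ such that
$$\theta(s(h))=\sum_\beta c_\beta\otimes s(f_\beta),\qquad\theta(s(h'))=\sum_\beta c'_\beta\otimes s(f_\beta).$$
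The element $s(h)s(h')-\langle h,h'\rangle$ has degree 2. The $(i,i')$ entry of its image vanishes if $z_i\ne z_{i'}$, by Step 4. Otherwise that entry has degree 2, by Step 3. Applying $\mathrm{id}\otimes\tau$, and arguing in the same way for the other pairs, we obtain
$$\sum_\beta c_\beta c'_\beta=\sum_\beta c'_\beta c_\beta=\langle h,h'\rangle1,\qquad\sum_\beta c_\beta^2=\sum_\beta c_\beta'^2=1. \tag{6.7}$$

Fourth moments of $q$-Gaussians are given by
$$\tau\big(s(g_1)s(g_2)s(g_3)s(g_4)\big)=\langle g_1,g_2\rangle\langle g_3,g_4\rangle+\langle g_1,g_4\rangle\langle g_2,g_3\rangle+q\langle g_1,g_3\rangle\langle g_2,g_4\rangle .$$
Let $\operatorname{tr}$ be the normalized matrix trace. The map $\theta$ preserves normalized traces. Evaluating on $s(h)s(h')s(h)s(h')$ and using (6.7) gives
$$2\langle h,h'\rangle^2+q=2\langle h,h'\rangle^2+q\sum_{\beta,\delta}\operatorname{tr}(c_\beta c'_\delta c_\beta c'_\delta).$$
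Since $q\ne0$, the last sum equals 1. Hence
$$\sum_{\beta,\delta}\|[c_\beta,c'_\delta]\|_2^2=2\sum_{\beta,\delta}\operatorname{tr}(c_\beta^2c_\delta'^2)-2=0 .$$

Thus the self-adjoint matrices $(\mathrm{id}\otimes\tau)\big(\theta(s(h))(1\otimes s(f))\big)$, for $h\in H$ and $f\in K$, all commute. After conjugation by one scalar unitary matrix, which we absorb into $v$, they are all diagonal. Then
$$\theta(s(h))=\operatorname{diag}\big(s(V_1h),\dots,s(V_th)\big)$$
for linear maps $V_i:H\to K$. These are isometries by (6.7). Since the $s(h)$ generate $N$, the map $\theta$ has the asserted form.

### Step 6. Uniqueness

Let $V,V':H\to K$ be isometries, and suppose that $b\in M$ satisfies $\Gamma_q(V)(a)\,b=b\,\Gamma_q(V')(a)$ for all $a\in N$. Put $z=(s(Ve_j))_\omega$ and $z'=(s(V'e_j))_\omega$. These lie in $\mathcal Z_1$, and $zb=bz'$. By (3.3),
$$\langle z,z'\rangle T_q(b)=E_M(zbz')=bE_M(z'^2)=b .$$
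As $|\langle z,z'\rangle|\le1$, the element $b$ is a scalar. If $b\ne0$, then $V=V'$.

The integer $t=(\operatorname{Tr}\otimes\tau)(\theta(1))$ is determined by $\theta$. By the above, a unitary intertwining two diagonal forms $(V_i)$ and $(V'_i)$ is a scalar matrix whose $(i,i')$ entry vanishes unless $V_i=V'_{i'}$. So the two lists agree up to order. ∎

## 7. Proof of Corollary B

Amplifying by $1/t$ reduces parts 1 and 2 to the case $t=1$. Write $M_r(K)^{t'}=p\,\mathbb M_n(M_r(K))\,p$ with $(\operatorname{Tr}\otimes\tau)(p)=t'$.

1. Necessity is Theorem A. For sufficiency, take $t'$ copies of one $\Gamma_q(V)$.
2. If $\theta$ maps onto $M_r(K)^{t'}$, its image has trivial relative commutant, so its diagonal form has only one summand. Thus $t'=1$. Looking at degree one shows that $\Gamma_q(V)$ is onto only if $V$ is onto. The converse is clear.
3. This follows from Theorem A with $n=1$ and the preceding observation on surjectivity.
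4. Let $N_0\subset N$ have finite index $\delta$. The basic construction gives a unital embedding $N\subset\langle N,e_{N_0}\rangle\cong N_0^{\delta}\subset N^{\delta}$. By part 1, $\delta$ is an integer. ∎

## 8. Proof of Theorem C

We use the comultiplication $\Delta:LG\to LG\bar\otimes LG$, $u_g\mapsto u_g\otimes u_g$. Ioana [Io] used it to show that certain other factors are not group factors.

Suppose that $\iota:N\to\mathbb M_m(LG)$ and $\kappa:LG\to\mathbb M_n(N)$ are injective $*$-homomorphisms. Put $A=N\bar\otimes N$ and
$$\theta=\big(\mathrm{id}\otimes(\kappa\otimes\kappa)\Delta\big)\circ\iota:\ N\to\mathbb M_m(\mathbb C)\otimes\mathbb M_n(N)\bar\otimes\mathbb M_n(N)=\mathbb M_{mn^2}(A).$$
This map is injective, so $x\ne0$.

**Finite bidegree.** We apply Section 4 with $M$ equal to the first copy of $N$, and $D$ equal to the tensor product of the remaining factors. Then
$$\mathcal C=L^2(\mathbb M_m(\mathbb C))\otimes\mathcal C_1\otimes\mathcal C_2,$$
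where $\mathcal C_1=L^2(\mathbb M_n(\mathbb C))\otimes L^2(N)\otimes L^2(N)$ and $\mathcal C_2=L^2(\mathbb M_n(N))$. Define unitary representations $\pi_i$ of $G\times G$ on $\kappa(1)\mathcal C_i\kappa(1)$ by
$$\pi_i(g,g')\xi=\kappa(u_g)\,\xi\,\kappa(u_{g'})^*.$$

The space $\mathcal C_1$ is a normal module over $\mathbb M_n(N)\bar\otimes\mathbb M_n(N)^{\rm op}$. So $\pi_1$ is contained in a multiple of the regular representation. By Fell's absorption principle, the same holds for $\pi_1\otimes\pi_2$.

Hence the two-sided action of $LG$ on $\mathcal C_1\otimes\mathcal C_2$ through $(\kappa\otimes\kappa)\Delta$ extends to $LG\bar\otimes LG^{\rm op}$. This verifies the hypothesis of Proposition 4.2. The same argument applies to the second copy of $N$. Therefore the entries of $x$ lie in
$$\widetilde{\mathcal E}=\bigoplus_{d,d'\ge0}(P_d\otimes P_{d'})\big(L^2(A)^\omega\big).$$

**Lowest weights.** The space $\widetilde{\mathcal E}$ is a graded module over $H$ in two commuting ways, one for each tensor factor. Let $\mathcal Z_{k,k'}$ consist of the vectors of bidegree $(k,k')$ killed by all left and right annihilation operators of both structures. This space is closed under adjoints, and it lies in $A^\omega$ by Lemma 2.1.

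Apply Lemma 3.1 to $\widetilde{\mathcal E}$ with the first structure, and then to each $\mathcal Z_k(\widetilde{\mathcal E})$ with the second. We find that $\widetilde{\mathcal E}$ is contained in the closed span of the sets $A\mathcal Z_{k,k'}A$. By (5.1), there are $k,k'$ and a self-adjoint unit vector $\zeta\in\mathcal Z_{k,k'}$ with $B_\zeta\ne0$.

The same two applications of Lemma 3.1 give
$$\Phi(a):=E_A(\zeta a\zeta)=(T_{q^k}\otimes T_{q^{k'}})(a),\qquad(T_{q^k}\otimes T_{q^{k'}})(a\zeta)=q^{k^2+k'^2}\,\Phi(a)\zeta .$$
These identities hold first for tensor products of polynomials, and then for all $a\in A$ by $L^2$-continuity. Proposition 5.1 yields $q^{k^2+k'^2}=q$, so $k^2+k'^2=1$. By symmetry we may assume $k'=0$. Then $\zeta=(\zeta_j\otimes1)_\omega$ for a bounded sequence $\zeta_j\in N$.

**Contradiction.** Write $\mathcal H=\mathcal H_1\otimes\mathcal H_2$, with $\mathcal H_1=\mathbb C^m\otimes L^2(N)^n$ and $\mathcal H_2=L^2(N)^n$. For $\eta_i,\eta_i'\in\mathcal H_i$, let $\varphi=\langle\,\cdot\,\eta_2,\eta_2'\rangle$, a normal functional on $\mathbb M_n(N)$. Then
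$$\langle B_\zeta(\eta_1\otimes\eta_2),\eta_1'\otimes\eta_2'\rangle=\lim_{j\to\omega}\big\langle(\mathrm{id}\otimes\varphi)(x_j)\,\eta_1,\ \eta_1'\zeta_j\big\rangle. \tag{8.1}$$
We have $(\mathrm{id}\otimes\varphi)(x_j)=(\mathrm{id}\otimes\kappa F)(\iota(s_j))$, where $F=(\mathrm{id}\otimes\varphi\kappa)\Delta$ is the Fourier multiplier
$$F(u_g)=\varphi(\kappa(u_g))\,u_g .$$
Since $\varphi\kappa$ is normal, the function $g\mapsto\varphi(\kappa(u_g))$ belongs to $c_0(G)$. So $F$ is compact on $\ell^2(G)$.

As $\iota(s_j)\to0$ weakly, the bounded sequence $(\mathrm{id}\otimes F)(\iota(s_j))$ tends to 0 in $\|\cdot\|_2$. By normality of $\kappa$, it follows that $(\mathrm{id}\otimes\varphi)(x_j)\to0$ strongly. Thus (8.1) vanishes for all $\eta_i,\eta'_i$, and $B_\zeta=0$. This contradicts the choice of $\zeta$.

Finally, if $N^t\cong LG$, then each of $N$ and $LG$ is a corner of a matrix algebra over the other, which we have just excluded. ∎
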